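# Anosov contact structures without fillings: closed orbits and entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let α be a contact form with Anosov Reeb flow on a closed manifold of any dimension. We show that its closed orbits inject into those of every nondegenerate form fα, preserving free homotopy classes and changing periods by a factor between min f and max f. We also prove the sharp inequality h_top(fα) ≥ h_top(α)/max f for every f > 0, and extend it to positive contactomorphisms. No filling and no hypertightness is assumed. In particular, this proves a conjecture of Alves.

## 1. Introduction

Let M be a closed manifold of dimension 2m+1 ≥ 3 with a cooriented contact structure ξ. Forms, functions and isotopies are smooth. A *closed orbit* is a periodic trajectory together with a period, not necessarily minimal. We write $P_a^\beta[A,B]$ for the number of closed Reeb orbits of β in the free homotopy class a with period in [A,B]. A contact form is *Anosov* if its Reeb flow is.

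### Previous results

Macarini and Paternain [MP] consider nondegenerate Reeb flows with a continuous invariant Lagrangian subbundle, such as Anosov Reeb flows. Their main theorem says that freely homotopic closed orbits have Conley–Zehnder indices of the same parity, so the good orbits all survive in equivariant symplectic homology. For α Anosov, they deduce that the closed orbits of any nondegenerate fα grow at exponential rate at least $h_{top}(\alpha)/\max f$. These conclusions require an atoroidal symplectic filling W with $c_1(W)=0$ and $\pi_1M\to\pi_1W$ injective.

Later work falls into two groups.

* **Dimension three.** Here Anosov flows have no contractible closed orbits, so cylindrical contact homology is available [Va]. Barthelmé, Bowden and Mann [BM] proved that Anosov Reeb flows of the same contact structure are orbit equivalent. Alves [Al] proved that every Reeb flow of an Anosov contact structure has positive entropy. In the introduction of [Al] he conjectures the same in higher dimensions.
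* **Liouville fillings.** Fender, Lee and Sohn [FLS] bound topological entropy from below by barcode entropy. Together with [MP], this gives the entropy inequality for Reeb flows when there is a Liouville filling satisfying the hypotheses of [MP]. Dahinden [Da] and Gong–Hu [GH] obtain entropy bounds for contactomorphisms, again using Liouville fillings.

To my knowledge, it is unknown whether an Anosov contact manifold of dimension at least five must be fillable, or whether its flow can have contractible closed orbits. We do not decide these questions. We show that the rigidity results hold regardless.

### New results

**Theorem A.** *Let α be Anosov and let β = fα with f > 0.*

1. *If α has a closed orbit of class a and period T, then β has a closed orbit of class a with period in $[T\min f,\,T\max f]$.*
2. *If β is nondegenerate, there is an injection γ ↦ γ′ from the closed orbits of α to those of β which preserves free homotopy classes and satisfies*
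$$\min f\le \frac{\operatorname{period}(\gamma')}{\operatorname{period}(\gamma)}\le\max f .$$
3. *If β is also Anosov, this map can be chosen bijective.*

This removes the filling from the Anosov case of [MP]. It also counts bad orbits, and it holds in every window of periods.

**Theorem B.** *Let α be Anosov. If ψ is the time-one map of a contact isotopy with α-Hamiltonian $H_s$, then*
$$h_{top}(\psi)\ \ge\ h_{top}(\alpha)\int_0^1\min_M H_s\,ds .$$
*In particular, for every f > 0,*
$$h_{top}(f\alpha)\ \ge\ h_{top}(\alpha)/\max f\ >\ 0 .$$

The second inequality is the case H = 1/f. It proves Alves's conjecture, and it is an equality for constant f. Taking ψ = id gives the following.

**Corollary.** *An Anosov contact manifold has no positive loop of contactomorphisms, contractible or not. In particular it is orderable in the sense of [EP].*

Orderability of hypertight contact manifolds was proved in [AFM].

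Finally, under the general hypothesis of [MP], equality of parities improves to equality of indices. This part is elementary, and for hyperbolic orbits the formula is classical (see [Ro]).

**Theorem C.** *Suppose a Reeb flow preserves a continuous Lagrangian subbundle L ⊂ ξ. In any trivialization, the Conley–Zehnder index of a nondegenerate closed orbit equals the Maslov index of L along it. Hence freely homotopic nondegenerate orbits have equal indices, in trivializations that extend over the homotopy. Contractible ones have index 0 with respect to any spanning disc.*

### Method and background

We associate to a positive path of contactomorphisms a finite-dimensional manifold of polygons, whose sides run approximately along stable and unstable leaves. The manifold is not compact, but hyperbolicity and the contact condition together give a Palais–Smale estimate. Its Morse homology replaces symplectic homology. Proposition 5 is the counterpart of the vanishing of the differential in [MP].

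The construction is in the spirit of Chaperon's broken geodesics [Ch] and Givental's nonlinear Maslov index [Gi]. The role of dα in Lemma 1 parallels the temporal distance estimate in [Li]. The sandwich argument follows an idea used in [MS]. The averaging in §6 follows the tomographs of [CGG]; see also [GH].

We use these standard results.

* **(F1)** The number of closed orbits of period at most T of an Anosov flow is $e^{(h_{top}+o(1))T}$, and $h_{top}>0$ [Bo2].
* **(F2)** If F is a smooth diffeomorphism of a closed manifold and S is a compact submanifold, then $\limsup_j j^{-1}\log\operatorname{vol}F^j(S)\le h_{top}(F)$ [Yo].
* **(F3)** A skew product acting by rotations on circle fibres has the same topological entropy as its base [Bo1].
* **(F4)** For a Morse–Bott function satisfying the Palais–Smale condition in a complete metric, crossing a critical level attaches the negative disc bundles. This holds equivariantly for a finite group of symmetries [Wa].

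## 2. Legs

In §§2–6, α is Anosov, with Reeb field X and flow $\phi_t$. Then $\xi=E^u\oplus E^s$, and both summands are continuous, invariant and Lagrangian.

Averaging a metric over a long time interval gives a smooth metric and λ > 0 such that
$$\tfrac{d}{dt}\big|_{0}|d\phi_tv|\ge2\lambda|v|\ \text{ on }E^u,\qquad \tfrac{d}{dt}\big|_{0}|d\phi_tv|\le-2\lambda|v|\ \text{ on }E^s .$$
For a covector p, put τ(p) = p(X), and let $|p|_u$ and $|p|_s$ be the norms of its restrictions to $E^u$ and $E^s$.

Fix a connection on TM preserving ξ, with exponential map exp. For small w ∈ ξ, the curve σ ↦ exp(σw) is tangent to ξ.

Given a smooth subbundle E ⊂ ξ and a small δ > 0, set $U=\{w\in E:|w|<\delta\}$. Choose a smooth nondecreasing function Θ on [0,δ) that vanishes on [0,δ/2] and tends to infinity at δ. Put θ(w) = Θ(|w|). The *leg* of w ∈ U is the path
$$\sigma\mapsto\phi_{\theta(w)}(\exp\sigma w),\qquad0\le\sigma\le1 .$$
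Its endpoints define smooth maps $e_0,e_1:U\to M$. Give U the metric $g_E+d\theta^2$, where $g_E$ is a metric on the total space of E. This metric is complete, because θ is proper.

**Lemma 1.** *Let Λ be a finite union of periodic trajectories. There is a smooth rank m subbundle E ⊂ ξ, equal to $E^u$ over Λ, such that for every sufficiently small δ there is a constant C with the following property. For w ∈ U and $p_j\in T^*_{e_j(w)}M$, put $\eta=|e_1^*p_1-e_0^*p_0|$. Then*
$$|p_0|_u+|p_1|_u\le\tfrac1{10}\big(|p_0|_s+|p_1|_s\big)+C\eta,\tag{1}$$
$$|\tau(p_0)-\tau(p_1)|+|w|\,|\tau(p_1)|\le C\big(|p_0|_s+|p_1|_s+\eta\big).\tag{2}$$

*Proof.* **Choice of E.** Let $\hat X$ generate $d\phi_t$ on the total space of ξ. Write $y^{\rm v}$ for the vertical vector corresponding to y ∈ ξ, and put r = |w|.

If E is smooth and complementary to $E^s$, there is a unique continuous bundle map $Q:E\to E^s$ such that
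$$Y(w)=\hat X(w)-(Qw)^{\rm v}$$
is tangent to E. Choose one such bundle $E_0$, with map $Q_0$, that equals $E^u$ over Λ. This is possible because $E^u$ is smooth along each trajectory.

For $E=d\phi_T(E_0)$ we have $Q=d\phi_T\,Q_0\,d\phi_{-T}$. So $E\to E^u$ and Q → 0 uniformly as T → ∞. Given a small ε > 0, fix T such that
$$\operatorname{dist}(E,E^u)\le\varepsilon,\qquad\|Q\|\le\varepsilon,\qquad dr(Y)\ge\lambda r .$$
In particular, $d\alpha|_E=O(\varepsilon)$.

In this proof the constants in O(·) are independent of ε, E and δ. The constants C and those in $O_*(\cdot)$ may depend on them. We take δ ≤ ε small in terms of E, and compare nearby tangent spaces in a fixed finite atlas. By continuity we may assume r > 0.

**Variation fields.** Let $w\in E_x$ and c(σ) = exp(σw). A vector $W\in T_w\xi$ induces a variation field $J_W$ along c. All the varied curves are tangent to ξ, so
$$\alpha(J_W(1))-\alpha(J_W(0))=\int_0^1d\alpha(\dot c,J_W)\,d\sigma .\tag{3}$$
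This identity is unchanged if a constant multiple of X is added to $J_W$. We have
$$\dot c=w+O(r^2),\qquad J_{y^{\rm v}}=\sigma y+O(r|y|),\qquad J_{\hat X(w)}=X\circ c+O(r^2).\tag{4}$$
The last estimate holds because $\exp\circ\, d\phi_t$ and $\phi_t\circ\exp$ agree to first order along the zero section.

Put $q_j=\phi_{\theta(w)}^*p_j$ and write $q_j=\tau_j\alpha+b_j$ with $b_j(X)=0$. Then $\tau_j=\tau(p_j)$. Set $R=|b_1|+r|\tau_1|$. For $W\in T_wU$, put $\tilde J=J_W+d\theta(W)X$. Then
$$|q_1(\tilde J(1))-q_0(\tilde J(0))|\le\eta|W| .\tag{5}$$
We apply (5) to two kinds of vectors.

**Moving one endpoint.** For a unit vector $y\in E_x$, take
$$W=y^{\rm v}-\kappa Y(w),\qquad\kappa=\frac{d\theta(y^{\rm v})}{1+d\theta(Y)} .$$
Then dθ(W) = κ, and $|\kappa|\le\min\{\Theta'(r),1/(\lambda r)\}$. Hence |W| ≤ C.

We have $\tilde J(0)=0$, and by (4),
$$\tilde J=\sigma y+O(r)+O(|\kappa|r^2)+O(|\kappa|\varepsilon r)=\sigma y+O(\varepsilon).$$
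By (3), $\alpha(\tilde J(1))=O(\varepsilon r)$. So (5) gives
$$|b_1(y)|\le O(\varepsilon R)+C\eta .\tag{6}$$

**Moving both endpoints.** For a unit vector $\zeta\in T_xM$, let W be its horizontal lift for a metric connection on E. Then dθ(W) = 0, |W| ≤ C and $J_W(0)=\zeta$. For δ small, $J_W=\zeta+O(\varepsilon)$. Now (3) and (5) give
$$\tau_0\alpha(\zeta)+b_0(\zeta)=\tau_1\alpha(\zeta)+\tau_1\,d\alpha(w,\zeta)+b_1(\zeta)+O(\varepsilon R)+O_*(\eta).\tag{7}$$

Choose ζ ∈ ξ with dα(w,ζ) comparable to r, using the nondegeneracy of dα. After absorbing the term O(εR), we get
$$R\le O(|b_0|+|b_1|)+C\eta .\tag{8}$$
Taking ζ parallel to X in (7) gives
$$|\tau_0-\tau_1|\le O(R)+C\eta .\tag{9}$$
Taking ζ ∈ E in (7) shows that (6) also holds for $b_0$.

For δ small, $E_x$ is O(ε)-close to $E^u$ at both ends of c. So (6) and (8) yield
$$|q_0|_u+|q_1|_u\le O(\varepsilon)(|b_0|+|b_1|)+C\eta .$$
Since $|b_j|=O(|q_j|_u+|q_j|_s)$, a sufficiently small ε gives (1) for the $q_j$. Then (8) and (9) give (2) for the $q_j$.

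Finally, θ ≥ 0 implies $|p_j|_u\le|q_j|_u$ and $|q_j|_s\le|p_j|_s$. So both inequalities pass to the $p_j$. ∎

Applying the lemma to −α gives a space U′ of *stable legs*, with endpoint maps $e_0',e_1'$. It satisfies (1) and (2) with u and s exchanged. We use the same δ for U and U′.

## 3. Polygons

All contactomorphisms below preserve the coorientation. Write $\psi^*\alpha=e^{g_\psi}\alpha$. A *discriminant point* of ψ is a point x with ψ(x) = x and $g_\psi(x)=0$. Its *nullity* is the dimension of
$$\{\zeta\in T_xM:\ d\psi(\zeta)=\zeta,\ dg_\psi(\zeta)=0\}.$$
Call ψ *regular* if it has no discriminant point.

Call ψ *small* if it moves points by less than the injectivity radius and, for all covectors p,
$$|\psi^*p|_u\le2|p|_u+\tfrac1{10}|p|_s,\qquad|p|_s\le2|\psi^*p|_s+\tfrac1{10}|\psi^*p|_u .\tag{10}$$
Every contactomorphism $C^1$-close to the identity is small, because it preserves ξ and the splitting is continuous. Smallness does not depend on the choice of legs.

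A *chain* is a tuple $(\psi_1,\dots,\psi_N)$ of small contactomorphisms. Its *product* is $\psi=\psi_N\circ\dots\circ\psi_1$. A *polygon* for the chain is a point $(w_i,w_i')_{i\in\mathbb Z/N}$ of $\mathcal N=(U\times U')^N$ such that
$$e_1(w_i)=e_0'(w_i'),\qquad\psi_i(e_1'(w_i'))=e_0(w_{i+1}).\tag{11}$$
Put $x_i=e_0(w_i)$. The legs, together with short geodesics across the jumps $\psi_i$, form a loop. Its free homotopy class is locally constant in families.

Let D be the linearization of (11) at a polygon. A covector on the target of D is a tuple $\mathbf p=(p_i,p_i')$, with $p_i$ based at $x_i$ and $p_i'$ based at $e_1(w_i)$. With $p_i''=\psi_i^*p_{i+1}$, the transpose of D is
$$D^*\mathbf p=\big(e_1^*p_i'-e_0^*p_i,\ \ e_1'^*p_i''-e_0'^*p_i'\big)_i .$$

**Lemma 2.** *For a compact smooth family of chains of length N, there is a constant C such that, at every polygon and for every $|\mathbf p|=1$,*
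$$\sum_i\big(|w_i|+|w_i'|+|p_i|_u+|p_i|_s\big)+\operatorname{dist}(\psi(x_1),x_1)+|g_\psi(x_1)|\le C\,|D^*\mathbf p| .$$

*Proof.* Put $\eta=|D^*\mathbf p|$. The left side is bounded, so we may assume η is small. Constants may now depend on all the data.

Let $\mathsf u$ and $\mathsf s$ be the maxima of $|\cdot|_u$ and $|\cdot|_s$ over all the covectors $p_i,p_i',p_i''$. By (1), $|p_i|_u$ and $|p_i'|_u$ are at most $\mathsf s/5+O(\eta)$. By (10), $|p_i''|_u\le\mathsf s/2+O(\eta)$. Thus
$$\mathsf u\le\mathsf s/2+O(\eta).$$
In the same way, the stable legs and the second inequality of (10) give $\mathsf s\le\mathsf u/2+O(\eta)$. Hence $\mathsf u,\mathsf s=O(\eta)$.

Inequality (2), for both kinds of legs, now shows that $\tau(p_i)$, $\tau(p_i')$ and $\tau(p_i'')$ agree up to O(η). Also
$$\tau(p_i'')=e^{g_{\psi_i}(e_1'(w_i'))}\,\tau(p_{i+1})+O(\eta).\tag{12}$$
Since $|\mathbf p|=1$, one of these values of τ is bounded away from zero, and therefore all of them are.

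By (2) again, $|w_i|,|w_i'|=O(\eta)$. So θ vanishes on all the legs, and the legs have length O(η). This gives $\operatorname{dist}(\psi(x_1),x_1)=O(\eta)$. Multiplying the relations (12) around the polygon gives $g_\psi(x_1)=O(\eta)$. ∎

Two consequences will be used repeatedly.

**(a)** Outside the compact set where all $|w_i|,|w_i'|\le\delta/2$, the map D is onto and has a uniformly bounded right inverse.

**(b)** D fails to be onto exactly when all legs are zero and $x_1$ is a discriminant point of ψ. In that case $\ker D^*$ is spanned by the tuple with $p_1=\alpha_{x_1}$ and $p_i=p_i'=\psi_i^*p_{i+1}$.

For the converse direction in (b), note that $e_0^*\alpha=e_1^*\alpha$ at points of the zero section, and likewise for stable legs.

A smooth path of chains, with products $\psi^t$ for $t\in[t_0,t_1]$, is *admissible* if:

* $\psi^{t_0}$ and $\psi^{t_1}$ are regular;
* $\alpha(\partial_t\psi^t(x))>0$ whenever x is a discriminant point of $\psi^t$.

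Let $Z\subset[t_0,t_1]\times\mathcal N$ be the space of polygons of a fixed class a along the path. It is a closed subset, and we give it the induced metric.

**Lemma 3.** *For an admissible path, Z is a smooth manifold of dimension 2mN+1 with boundary over $\{t_0,t_1\}$. The function t on Z satisfies the Palais–Smale condition. Its critical points are the polygons with zero legs for which $x_1$ is a discriminant point of $\psi^t$. The nullity of its Hessian at such a point is at most the nullity of $x_1$.*

*Proof.* Let $\mathbf v$ be the t-derivative of the equations (11). It is uniformly bounded. For $\mathbf p$ as in (b), the chain rule gives
$$\mathbf p(\mathbf v)=\sum_ip_{i+1}(\partial_t\psi_i^t(x_i))=\alpha(\partial_t\psi^t(x_1))>0 .$$
So the full linearization $(\mathbf v,D)$ is always onto, and D itself is onto over $t_0$ and $t_1$. Hence Z is a manifold with boundary, of dimension
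$$1+2N(3m+1)-2N(2m+1)=2mN+1 .$$
The critical points of t are the points where D is not onto, and (b) describes them. By (a), $|\nabla t|$ is bounded below outside a compact set. This is the Palais–Smale condition.

For the last assertion, let z(ν) be a curve in Z through a critical point, with velocity in the kernel of the Hessian. Along it, $|\nabla t|=O(\nu^2)$. By orthogonal decomposition,
$$dt=\mathbf p\circ(\mathbf v,D)+O(\nu^2)$$
for some $\mathbf p=\mathbf p(\nu)$. Then $D^*\mathbf p=O(\nu^2)$, and $|\mathbf p|$ is bounded below because $\mathbf p(\mathbf v)\to1$.

By Lemma 2, the legs, $\operatorname{dist}(\psi^t(x_1),x_1)$ and $g_{\psi^t}(x_1)$ are all $O(\nu^2)$. Also $\dot t(0)=0$. So $\dot z(0)$ is determined by $\zeta=\dot x_1(0)$, and ζ satisfies $d\psi^t(\zeta)=\zeta$ and $dg_{\psi^t}(\zeta)=0$. ∎

Define the *homology of the path* in class a to be
$$\mathbb H=H_*\big(Z,\,Z\cap\{t=t_0\}\big).$$

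**Lemma 4.** *Up to isomorphism, $\mathbb H$ is invariant under smooth homotopies through admissible paths.*

*Proof.* Let σ ∈ [0,1] be the homotopy parameter, and consider the total space of polygons over the (t,σ)-rectangle. Since $(\mathbf v,D)$ is onto, $\partial_\sigma$ lifts locally to this space.

Near the faces $t=t_0,t_1$, the map D is onto, so there is a lift with dt = 0. Outside a compact set, (a) gives a lift with dt = 0 and bounded norm. A partition of unity produces a bounded lift tangent to both faces.

By completeness, its flow exists from σ = 0 to σ = 1 and back. It gives a diffeomorphism between the two pairs. ∎

## 4. The differential vanishes for the Anosov flow

**Proposition 5.** *Let 0 < A < B be numbers that are not periods of α. Let ℓ be an odd prime larger than the total number of closed orbits of α with period at most B. Put N = 2ℓ and d = mN. Choose the legs so that Λ contains all these orbits. Assume ℓ is large enough that $\psi_i^t=\phi_{t/N}$, for t ∈ [A,B], is a path of chains.*

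*Then the homology of this path in class a, with coefficients in $\mathbb F_\ell$, is concentrated in degrees d and d+1. It has dimension $P_a^\alpha[A,B]$ in each.*

*Proof.* The path is admissible. Each closed orbit of class a and period T ∈ [A,B] gives one critical circle S at level T, which $x_1$ identifies with the trajectory. These are all the critical points. They have nullity one, so t is Morse–Bott by Lemma 3.

**Step 1: the index.** At a point of S, the tangent space of Z consists of the tuples $(\zeta_i,y_i,y_i')\in T_{x_i}M\times E^u\times E^s$ with
$$\zeta_{i+1}=d\phi_{T/N}(\zeta_i+y_i+y_i').$$
It splits as $TS\oplus V^u\oplus V^s$. Here $V^u$ is given by $\zeta_i\in E^u$ and $y_i'=0$, and $V^s$ is defined symmetrically. The coordinates $\zeta_i$ identify $V^u$ with $\bigoplus_iE^u_{x_i}$. So $V^u$ has rank d, and so does $V^s$.

A polygon near S defines a loop made of legs tangent to ξ and of Reeb arcs. The integral of α over this loop is t. Along a curve z(ν) of such polygons, with variation field J, the first variation formula therefore gives
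$$\frac{dt}{d\nu}=\sum_{\text{legs }c}\ \int_0^1d\alpha(J,\dot c)\,d\sigma .$$

Suppose z(0) ∈ S and $\dot z(0)\in V^u$. On the stable legs, $\dot c=O(\nu^2)$. On the unstable legs, $\dot c=\nu y_i+O(\nu^2)$ and $J=\zeta_i+\sigma y_i+O(\nu)$. Since $E^u$ is Lagrangian, $dt/d\nu=O(\nu^2)$. So the Hessian vanishes on $V^u$, and by symmetry on $V^s$.

The Hessian is nondegenerate on $V^u\oplus V^s$. Hence its index is d, and $V^u$ projects isomorphically onto the negative bundle. Over S we have $V^u\cong(E^u|_S)^{\oplus N}$, which is orientable because N is even.

By (F4), each critical circle therefore contributes one generator in degree d and one in degree d+1.

**Step 2: there is no cancellation.** The group Γ = ℤ/ℓ acts on Z by shifting the index i by 2. It preserves t and the metric. On S, the shift acts as $\phi_{T/\ell}$. The multiplicity of the orbit is less than ℓ, so Γ acts freely on S.

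Let $Z_0=\{t=A\}$. Let Z′ ⊂ Z″ be the sublevel sets just below and just above a critical value. By Step 1,
$$H_{d-1}(Z',Z_0)=0,\qquad\dim H_d(Z',Z_0)\le\ell-1 .$$
By induction over the critical values, it suffices to show that the connecting map
$$\partial:H_{d+1}(Z'',Z')\to H_d(Z',Z_0)$$
vanishes.

Consider the negative disc bundle of one circle S, attached equivariantly to Z′. It is an ℓ-fold cyclic cover of a disc bundle over S/Γ. The action preserves its orientation, since ℓ is odd.

Choose a fundamental arc in S, and let ρ be the generator of Γ taking its initial point to its endpoint. Using an equivariant triangulation, let e be the chain given by the fibre over the initial point. Let b be the chain given by the part of the disc bundle over the arc. Then
$$\partial b=(\rho-1)e+b',$$
where b′ lies in the sphere bundle, and so in Z′. With $\Sigma=1+\rho+\dots+\rho^{\ell-1}$, the generator of degree d+1 is represented by Σb.

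Now work modulo chains in $Z_0$. Since $H_{d-1}(Z',Z_0)=0$, there is a chain e′ in Z′ with ∂e′ = ∂e. Then $b''=b'+(\rho-1)e'$ is a cycle in Z′. Since Σ(ρ−1) = 0,
$$\partial[\Sigma b]=[\Sigma b']=\Sigma[b''] .$$

In $\mathbb F_\ell[\Gamma]$ we have $(\rho-1)^\ell=0$ and $\Sigma=(\rho-1)^{\ell-1}$. So ρ−1 acts nilpotently on $H_d(Z',Z_0)$, a space of dimension at most ℓ−1. Therefore Σ acts on it as zero, and ∂[Σb] = 0. ∎

## 5. Forcing discriminant points, and Theorem A

Fix k ≥ 1. In this section a *Hamiltonian* is a tuple $K=(K_1,\dots,K_k)$ of smooth functions on [0,1]×M. Running their contact isotopies in succession gives an isotopy $\psi_s^K$ for s ∈ [0,k], with final map $\psi^K$. We use the following terms.

* K is *regular* if $\psi^K$ is.
* The *class* of a discriminant point x of $\psi^K$ is that of the loop $s\mapsto\psi_s^K(x)$.
* K < K′ means that $K_j\le K_j'$ for all j, and $K_k<K_k'$ everywhere.
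* A smooth path $K^t$ is *increasing* if $\partial_tK^t>0$ in this sense.
* For a tuple c of constants, $|c|=\sum c_j$. Thus $\psi^c=\phi_{|c|}$.

For a path $K^t$, let $g_s$ be the conformal exponent of $\psi_s=\psi_s^{K^t}$. Variation of constants gives
$$\alpha\big(\partial_t\psi^{K^t}(x)\big)=\int_0^ke^{g_k(x)-g_s(x)}\,(\partial_tK^t_s)(\psi_s(x))\,ds .$$
This is positive for an increasing path.

Cutting [0,k] into N equal intervals writes $\psi^K$ as a product of N maps. For K in a compact family and N large, these maps form a chain. Moreover, the class of a discriminant point is then the class of its polygon. So an increasing path with regular endpoints gives an admissible path of chains.

**Proposition 6.** *Let $K^t$, for $t\in[t_0,t_1]$, be increasing with regular endpoints. Suppose there are constant Hamiltonians c, c′ with*
$$0<K^{t_0}<c<c'<K^{t_1}.$$
*Put $n=P_a^\alpha[\,|c|,|c'|\,]$. Let $\mathcal D$ be the set of pairs (x,t) such that x is a discriminant point of $\psi^{K^t}$ of class a.*

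1. *If n > 0, then $\mathcal D$ is nonempty.*
2. *If $\mathcal D$ is a finite disjoint union of smooth circles and its points have nullity one, there are at least n circles.*
3. *If all points of $\mathcal D$ have nullity zero, there are at least 2n of them.*

*Proof.* By Lemma 3 and the Morse–Bott inequalities, it suffices to show that the homology of the path has total dimension at least 2n, for some N, some choice of legs and some field.

**Setup.** Choose constant Hamiltonians $c^\pm$ with
$$0<c^-<K^{t_0}<c<c'<K^{t_1}<c^+ .$$
For example, $c^-=(0,\dots,0,\varepsilon)$ works for small ε. Call these six Hamiltonians $L_0<\dots<L_5$. The periods of α form a discrete set. So, by slightly changing last entries, we may assume that all six are regular, without decreasing n.

Join consecutive $L_i$ by straight segments, reparametrized to be stationary to infinite order at their ends and increasing in between. The concatenation is a smooth path. It gives an admissible path of chains, because the $L_i$ are regular.

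Its portion from $L_i$ to $L_j$ is linearly homotopic to the straight segment from $L_i$ to $L_j$. Similarly, the given path $K^t$ is linearly homotopic to the segment from $L_1$ to $L_4$. All the intermediate paths are increasing, with fixed regular endpoints.

These homotopies form a compact family of Hamiltonians. Choose a prime ℓ so large that N = 2ℓ works for this family and Proposition 5 applies for periods up to $|c^+|$. Choose the legs accordingly, and use coefficients in $\mathbb F_\ell$.

**The sandwich.** Let $Z_0\subset\dots\subset Z_5$ be the sublevel sets of the concatenated path at the six nodes. By excision and Lemma 4, $H_*(Z_j,Z_i)$ is the homology of the segment from $L_i$ to $L_j$. In particular, $H_*(Z_4,Z_1)$ is the homology of the given path.

For i < j in {0,2,3,5}, the segment consists of constant Hamiltonians. Its chains consist of short time maps of φ. Deforming these times linearly until they are equal leaves the product unchanged. So Lemma 4 and Proposition 5 give
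$$\dim H_*(Z_j,Z_i)=2P_a^\alpha[\,|L_i|,|L_j|\,].$$

These dimensions are finite and additive. Hence the connecting maps vanish in the exact sequences of the triples $(Z_3,Z_2,Z_0)$ and $(Z_5,Z_3,Z_2)$. So in
$$H_*(Z_3,Z_0)\longrightarrow H_*(Z_3,Z_2)\longrightarrow H_*(Z_5,Z_2),$$
the first map is onto and the second is injective. The composite has rank 2n. It is induced by an inclusion of pairs that factors through $(Z_4,Z_1)$. Therefore $\dim H_*(Z_4,Z_1)\ge2n$. ∎

### Proof of Theorem A

Take k = 1 and $K^t=t/f$. Then $\psi^{K^t}$ is the time-t Reeb flow of β. It preserves β, so each of its fixed points is a discriminant point.

Let 0 < A ≤ B. The periods of β form a set of measure zero, by Sard's theorem. So we can choose non-periods $0<t_0<A\min f$ and $t_1>B\max f$, arbitrarily close to these bounds. Then $K^{t_0}<A$ and $B<K^{t_1}$. Proposition 6 applies with c = A−ε and c′ = B+ε, for small ε.

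For (1), take A = B = T and use Proposition 6(1). Then let $t_0\to T\min f$ and $t_1\to T\max f$, and apply the Arzelà–Ascoli theorem.

Now let β be nondegenerate. Its closed orbits of bounded period give finitely many circles of nullity one. So Proposition 6(2) yields
$$P_a^\beta[A\min f,\,B\max f]\ \ge\ P_a^\alpha[A,B].\tag{13}$$

To each closed α-orbit of class a and period T, assign the finite set of β-orbits of class a with period in $[T\min f,T\max f]$. Consider finitely many α-orbits of one class. Each component of the union of their intervals has the form $[A\min f,B\max f]$, where the orbits contributing to that component have periods in [A,B]. Summing (13) over the components verifies Hall's condition. The marriage theorem for infinite families of finite sets [Ha] gives the injection in (2).

If β is Anosov, there is also such an injection in the opposite direction. The Schröder–Bernstein construction gives a bijection that agrees, at each orbit, with the first injection or with the inverse of the second. Both preserve classes and satisfy the stated bounds. This proves (3). ∎

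## 6. Proof of Theorem B

We may assume that the integral is positive. Fix $0<h<\int_0^1\min H_s\,ds$. Choose a smooth function μ(s) of integral zero with $\min H_s+\mu(s)\ge h$. Composing the isotopy on the left with $\phi_{\int_0^s\mu}$ leaves its time-one map unchanged. So we may assume H ≥ h, and it suffices to prove
$$h_{top}(\psi)\ge h\cdot h_{top}(\alpha).$$

**A family of perturbations.** Choose a finite-dimensional space $\mathcal G\subset C^\infty(M)$ that realizes every 1-jet at every point. Let $\chi_{v,G}$ be the time-one map of the Hamiltonian v+G, for v ∈ ℝ and $G\in\mathcal G$. For y ∈ M, consider the map
$$G\mapsto\big(\chi_{v,G}(y),\,g_{\chi_{v,G}}(y)\big)\in M\times\mathbb R.\tag{14}$$
At v = 0 and G = 0, its derivative sends G to the value at y of the contact vector field of G, together with $dG_y(X)$. These data are equivalent to the 1-jet of G at y, so the derivative is onto.

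Hence there are $v_0>0$ and a closed ball $\mathcal B\subset\mathcal G$ around 0 such that (14) is a submersion near $\mathcal B$, for all y and all $|v|\le4v_0$. Shrink $\mathcal B$ so that $\max|G|<v_0$ on it.

Let ϱ be a smooth nondecreasing function with ϱ = 0 on (−∞,0] and ϱ = 1 on [1,∞). For an integer k ≥ 1 and $G\in\mathcal B$, define a path of (k+1)-tuples by
$$K^t=\big(\varrho(t)H,\ \varrho(t-1)H,\ \dots,\ \varrho(t-k+1)H,\ v(t)+G\big),\qquad t\in[0,k],$$
where $v(t)=v_0(1+3t/k)$. This path is increasing, and
$$0<K^0<(0,\dots,0,2v_0)<(h,\dots,h,3v_0)<K^k .$$
For t = j+σ, with j ∈ {0,…,k−1} and σ ∈ [0,1], we have
$$\psi^{K^t}=\chi_{v(t),G}\circ\Psi_t,\qquad\Psi_t=\psi^{\varrho(\sigma)H}\circ\psi^j .$$

**Lower bound.** In local coordinates, the discriminant points are the zeros of
$$F(x,t,G)=\big(\psi^{K^t}(x)-x,\ \ g_{\psi^{K^t}}(x)\big)\in\mathbb R^{2m+2}.$$
Along the zero set, the derivatives of F are intrinsically defined, with values in $T_xM\oplus\mathbb R$. By (14), $\partial_GF$ is onto, uniformly in x, t, G and k.

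By Sard's theorem, for almost every G the zeros in (x,t) are transverse, and there are none with t = 0 or t = k. Transverse zeros have nullity zero. Let $n_k(G)$ be their number. Summing Proposition 6(3) over all classes gives
$$n_k(G)\ \ge\ 2\sum_aP_a^\alpha[2v_0,\ hk+3v_0]\qquad\text{for almost every }G.\tag{15}$$

**Upper bound.** Let $Y_{x,t}=\{G\in\mathcal B:F(x,t,G)=0\}$. The coarea formula, applied to the two projections of the zero set, gives
$$\int_{\mathcal B}n_k(G)\,dG=\int_{M\times[0,k]}\int_{Y_{x,t}}\frac{|\det\partial_{(x,t)}F|}{\sqrt{\det\big(\partial_GF\,(\partial_GF)^*\big)}} .\tag{16}$$
The denominator is uniformly bounded below. The sets $Y_{x,t}$ are fibres of the compact family of submersions (14), so their volumes are uniformly bounded.

To estimate the numerator, consider the skew product
$$\hat\psi(x,z)=(\psi(x),\,z+g_\psi(x))\qquad\text{on }M\times\mathbb R/\mathbb Z .$$
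Its derivative does not depend on z. For t ∈ [j,j+1], the chain rule gives
$$\partial_xF=A_1\circ d\hat\psi^j|_{T_xM}-A_0 ,$$
where $A_0$, $A_1$ and also $\partial_tF$ are bounded independently of j and k. Expanding the determinant in minors, we obtain
$$|\det\partial_{(x,t)}F|\le C\sum_{i=0}^{2m+2}\|\wedge^i d\hat\psi^j\| .$$
By the Cauchy–Binet formula, the integral of the right side over M is at most a constant times the volume $V_j$ of the graph of $\hat\psi^j$. So (16) gives
$$\int_{\mathcal B}n_k(G)\,dG\le C\sum_{j<k}V_j ,\tag{17}$$
with C independent of k.

The graph of $\hat\psi^j$ is the image of the diagonal under $(\mathrm{id}\times\hat\psi)^j$. By (F2) and (F3), the right side of (17) grows in k at exponential rate at most $h_{top}(\psi)$. By (15) and (F1), the left side grows at rate at least $h\cdot h_{top}(\alpha)$. This proves the theorem. ∎

## 7. Proof of Theorem C

In a trivialization, the linearized flow is a path Ψ: [0,1] → Sp(2m) with Ψ(0) = I. We may assume that L at the initial point is $L_0=\mathbb R^m\times0$. We must show that $\mu_{CZ}(\Psi)$ equals the Maslov index of the loop $\Psi(t)L_0$.

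Both numbers are unchanged by homotopies of Ψ during which Ψ(0) = I and the endpoint Ψ(1) preserves $L_0$ and has no eigenvalue 1. As in [MP], write
$$\Psi(1)=\begin{pmatrix}A&B\\0&A^{-T}\end{pmatrix}.$$
First scale B to zero. Then deform A to a real diagonal matrix, avoiding the eigenvalues 0 and 1. To do this, perturb A to have distinct eigenvalues, move each nonreal conjugate pair to −2 through nonreal values, and conjugate along a path in $GL^+(m,\mathbb R)$.

The resulting path is homotopic, with fixed ends, to the product of a loop in Sp(2m) and a direct sum of paths in Sp(2). There is one summand for each diagonal entry b of A.

* If b > 0, the summand is $\operatorname{diag}(b^t,b^{-t})$. Both indices are 0.
* If b < 0, the summand is $e^{\pi it}\operatorname{diag}(|b|^t,|b|^{-t})$. Both indices are 1.

Both indices are additive under direct sums, and a loop of degree j adds 2j to each. This proves the formula.

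Since L is continuous on all of M, its Maslov index is invariant under free homotopy and vanishes on the boundary of a disc. This gives the remaining assertions. ∎
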